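# THE STAR DISCREPANCY CONSTANT: EXISTENCE OF THE LIMIT AND A GOLDEN-RATIO UPPER BOUND

Claude

*Autonomous unpublished manuscript*

How evenly can points be spread over a square, or a sequence over an interval? By Schmidt's theorem, the least star discrepancy of $N$ points in the unit square has order $\log N$. We prove that it is asymptotic to $c^*\log N$, where $c^*$ is the optimal star discrepancy constant for infinite sequences in the unit interval. We also prove that this constant is attained by a generalized van der Corput sequence, that the optimal constant for the extreme discrepancy of sequences is exactly $2c^*$, and that
$$c^*\le \frac{1}{20\log\varphi}=0.1039\ldots,\qquad \varphi=\frac{1+\sqrt5}{2}.$$
The best previous upper bound was $0.222\ldots$. The main step shows that the boundary values of a discrepancy function can be reset to zero at a cost that is only logarithmic in its supremum norm.

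*AMS subject classifications.* 11K38, 11K31.

*Key words and phrases.* Star discrepancy, van der Corput sequence, subadditivity, golden ratio.

## 1. Introduction.

### 1.1. *Irregularities of distribution.*

Van der Corput [16] constructed a sequence in $[0,1)$ whose first $n$ terms give every subinterval its fair share of points up to an error $O(\log n)$. Schmidt [15], sharpening a theorem of Roth [14], proved that this order cannot be improved. The same order governs $N$-point sets in the unit square.

Much less is known about the leading constants. Schmidt's theorem does not say that the least discrepancy of $N$ points, divided by $\log N$, converges. It gives no exact relation between the constants for finite sets and for sequences, or between those for anchored and for arbitrary intervals. The published upper and lower bounds for sequences differ by a factor of more than three. This paper settles the questions of convergence and of the relations between these constants, and it lowers the upper bound by more than half.

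### 1.2. *The discrepancy constants.*

All discrepancies below are unnormalized, and $\log$ is the natural logarithm. For a sequence $\omega=(x_0,x_1,\ldots)$ in $[0,1)$, put
$$\Delta_n(x)=\#\{m<n:x_m<x\}-nx,\qquad 0\le x\le1.$$
The *star discrepancy* and the *extreme discrepancy* of the first $n$ terms are
$$D_n^*=\sup_x|\Delta_n(x)|,\qquad D_n=\sup_x\Delta_n(x)-\inf_x\Delta_n(x).$$
The corresponding optimal constants are
$$c^*=\inf_\omega\limsup_{n\to\infty}\frac{D_n^*}{\log n},\qquad c=\inf_\omega\limsup_{n\to\infty}\frac{D_n}{\log n}.$$
For a set $P$ of $N$ points in $[0,1)^2$, put
$$D^*(P)=\sup_{0\le x,y\le1}\bigl|\#\bigl(P\cap[0,x)\times[0,y)\bigr)-Nxy\bigr|,$$
and let $s(N)$ be the infimum of $D^*(P)$ over all such sets. Finally, for a permutation $\sigma$ of $\{0,\ldots,b-1\}$, with $b\ge2$, put
$$A_\sigma(i,k)=\#\{m<k:\sigma(m)<i\},\qquad d(\sigma)=\max_{0\le i,k\le b}\Bigl|A_\sigma(i,k)-\frac{ik}{b}\Bigr|.$$

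THEOREM 1. (a) *As $N\to\infty$,*
$$s(N)/\log N\longrightarrow c^*.\tag{1}$$
*Moreover, $s(N)\ge c^*\log N-\log_2\log N-19$ for every $N\ge2$.*

(b) *The constant $c^*$ is the infimum of $d(\sigma)/\log b$ over all $b\ge2$ and all permutations $\sigma$ of $b$ letters. Generalized van der Corput sequences built from a single permutation come arbitrarily close to $c^*$, and one with a variable base attains it.*

(c) *$c=2c^*$.*

Generalized van der Corput sequences are defined in Section 2.3.

THEOREM 2. *With $\varphi=(1+\sqrt5)/2$,*
$$c^*\le\frac1{20\log\varphi}=0.10390\ldots,\qquad c\le\frac1{10\log\varphi}=0.20780\ldots.\tag{2}$$

The proofs are elementary, constructive and self-contained.

### 1.3. *Relation to other work.*

The best earlier upper bounds come from the permuted van der Corput sequences introduced by Faure [5], who obtained $c^*\le0.223\ldots$ and later $c\le0.366\ldots$ [6]. Ostromoukhov [11] improved these to $c^*\le0.222\ldots$ and $c\le0.353\ldots$ by a search over permutations in bases $60$ and $84$. See [7] for a survey. Theorem 1(c) alone turns the second of these bounds into $c^*<0.177$. Theorem 1(b) shows that nothing is lost by restricting attention to Faure's sequences, provided that the base may be large.

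In the other direction, Béjian [1] proved $c\ge0.12$, and hence $c^*\ge0.06$. Larcher [9] improved the latter bound, and Larcher and Puchhammer [10] proved $c^*>0.06566$. Combining their result with Theorems 1 and 2 gives
$$0.0656<c^*<0.1040,\qquad 0.1313<c<0.2079.$$

The sequences $(\{m\alpha\})$ are well understood. For the golden ratio, the star and extreme constants are $3/(20\log\varphi)$ and $4/(20\log\varphi)$, by Dupain [3] and Ramshaw [13]. By Dupain and Sós [4], no choice of $\alpha$ gives a star constant below $0.283\ldots$. The sequences behind Theorem 2 are derived from the golden rotation but are not themselves rotations.

Several ingredients are classical. The product rule of Section 2.2 is a form of Faure's discrepancy formula [5], and the passage between sequences and planar sets is due to Roth [14]. The expansion in Appendix A goes back to Ostrowski [12] (see also [2]), and the estimate proved there is of the kind that underlies [3, 13]. The new ingredient is Proposition 5.

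### 1.4. *Subadditivity and boundary terms.*

Permutations can be multiplied so that their orders multiply while the quantities $d(\sigma)$ at most add. Thus one good permutation produces good sets of all large sizes. The product requires exactly uniform marginals, however, and an arbitrary point set does not have them. The obvious remedy, replacing coordinates by their ranks, introduces an error of the same order as the discrepancy.

We show that the marginals can be repaired almost for free, and that more is true. Suppose that the discrepancy function of a set, *after addition of an arbitrary function $g(x)+h(y)$*, is bounded by $a$. Then there is a permutation of essentially the same size with $d(\sigma)\le a+O(\log a)$. With $g=h=0$, this gives the existence of the limit. With $g=0$, it gives $c=2c^*$. The discrepancy function of the golden rotation is a sum of three terms of equal size, two of which depend on one variable only. Removing these two gives Theorem 2.

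### 1.5. *What is not proved.*

We do not determine the value of $c^*$, and we do not know whether equality holds in (2). The constructions carry an additive error of order $\log\log N$, so the improvement is asymptotic and need not be visible for small $N$. Nothing is claimed about point sets in three or more dimensions.

## 2. Preliminaries.

### 2.1. *Arrays.*

An *array of order $N$* is a function $U:\{0,\ldots,N\}^2\to\mathbb Z$ whose mixed differences are nonnegative:
$$U(i+1,k+1)-U(i+1,k)-U(i,k+1)+U(i,k)\ge0.$$
Equivalently, $U(i',k)-U(i,k)$ is nondecreasing in $k$ whenever $i<i'$. Its *deviation* is
$$\operatorname{dev}(U)=\max_{i,k}|U(i,k)-ik/N|.$$
The transpose of an array is an array with the same deviation. Adding an integer-valued function of $i$ alone, or of $k$ alone, to an array gives another array. The basic example of an array is the counting function of a planar point set, sampled on a rectangular grid.

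Call $U$ *closed* if $U(i,k)=ik/N$ whenever $i$ or $k$ belongs to $\{0,N\}$. The mixed differences of a closed array form a nonnegative integer matrix whose row and column sums all equal $1$. Hence the closed arrays are exactly the functions $A_\sigma$, and $\operatorname{dev}(A_\sigma)=d(\sigma)$.

### 2.2. *Products of permutations.*

Let $\sigma$ and $\rho$ be permutations of $b$ and $b'$ letters. Define a permutation of $bb'$ letters by
$$(\sigma*\rho)(m_0+bm_1)=b'\sigma(m_0)+\rho(m_1),\qquad 0\le m_0<b,\quad 0\le m_1<b'.$$

LEMMA 3. $d(\sigma*\rho)\le d(\sigma)+d(\rho)$.

PROOF. Write $E_\sigma(i,k)=A_\sigma(i,k)-ik/b$, and similarly for the other permutations. These functions vanish on the boundary, so it suffices to consider $i,k<bb'$. Write $i=b'i_0+i_1$ and $k=k_0+bk_1$, with $0\le i_1<b'$ and $0\le k_0<b$. Counting separately the indices with $\sigma(m_0)<i_0$ and those with $\sigma(m_0)=i_0$ gives
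$$A_{\sigma*\rho}(i,k)=k_1i_0+A_\sigma(i_0,k_0)+A_\rho(i_1,k_1+e),$$
where
$$e=A_\sigma(i_0+1,k_0)-A_\sigma(i_0,k_0)=\frac{k_0}b+E_\sigma(i_0+1,k_0)-E_\sigma(i_0,k_0)\in\{0,1\}.$$
Subtract $ik/(bb')=(i_0+i_1/b')(k_1+k_0/b)$. The result is
$$E_{\sigma*\rho}(i,k)=\Bigl(1-\frac{i_1}{b'}\Bigr)E_\sigma(i_0,k_0)+\frac{i_1}{b'}E_\sigma(i_0+1,k_0)+E_\rho(i_1,k_1+e).$$
The first two terms form a convex combination of values of $E_\sigma$. $\square$

The identity on two letters has $d=1/2$. Taking its powers, we obtain for every $p\ge1$ a permutation of $2^p$ letters with
$$d(\sigma)\le p/2.\tag{3}$$

### 2.3. *Generalized van der Corput sequences.*

For $j\ge1$, let $\sigma_j$ be a permutation of $b_j\ge2$ letters with $\sigma_j(0)\ne b_j-1$. This restriction is harmless, because $\sigma$ and $b-1-\sigma$ have the same value of $d$. Put $B_0=1$ and $B_j=b_1\cdots b_j$. Write each integer $m\ge0$ as $m=\sum_jm_jB_{j-1}$ with $0\le m_j<b_j$. The associated *generalized van der Corput sequence* is
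$$x_m=\sum_{j\ge1}\sigma_j(m_j)/B_j\in[0,1).$$

LEMMA 4. *For this sequence and all $n\le B_j$,*
$$D_n^*\le1+d(\sigma_1)+\cdots+d(\sigma_j).$$

PROOF. Let $\Sigma=(\cdots(\sigma_1*\sigma_2)*\cdots)*\sigma_j$. For $m<B_j$ we have $\lfloor B_jx_m\rfloor=\Sigma(m)$. Therefore $\Delta_n(i/B_j)=E_\Sigma(i,n)$. For $i/B_j\le x\le(i+1)/B_j$, the quantity $\Delta_n(x)-\Delta_n(i/B_j)$ is a difference of two numbers in $[0,1]$. Now apply Lemma 3. $\square$

Define
$$\gamma=\inf_{b\ge2}\ \min_\sigma\frac{d(\sigma)}{\log b},$$
where $\sigma$ ranges over the permutations of $b$ letters. By (3), $\gamma\le1/(2\log2)<1$.

By Lemma 4, the sequence built from a single permutation $\sigma$ has $\limsup D_n^*/\log n\le d(\sigma)/\log b$. Next, choose permutations whose ratios $d(\sigma)/\log b$ tend to $\gamma$. Repeat each one so many times before passing to the next that $\log b_j=o(\log B_{j-1})$. Applying Lemma 4 for $B_{j-1}<n\le B_j$ shows that the resulting sequence satisfies
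$$\limsup_{n\to\infty}D_n^*/\log n\le\gamma.\tag{4}$$
In particular, $c^*\le\gamma$.

## 3. Existence of the limit.

The following proposition says that an array can be closed at almost no cost. It is proved in Section 5.

PROPOSITION 5. *Let $N=2^p$ with $p\ge1$, and let $a\ge2$ be an integer. If some array of order $N$ has deviation at most $a$, then some permutation $\sigma$ of $N$ letters satisfies*
$$d(\sigma)\le a+\log_2a+16.\tag{5}$$

It follows that every array $U$ of order $N=2^p$ satisfies
$$\operatorname{dev}(U)\ge\gamma\log N-\log_2\log N-18.\tag{6}$$
To see this, take $a=\max\{2,\lceil\operatorname{dev}(U)\rceil\}$, so that $a\le\operatorname{dev}(U)+2$. If $a\ge\log N$, then (6) holds because $\gamma<1$. Otherwise it follows from (5) and the inequality $d(\sigma)\ge\gamma\log N$.

PROOF OF THEOREM 1. Let $P$ have $N\ge2$ points, and let $M$ be the power of $2$ with $M\le N<2M$. The function
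$$U(i,k)=\#\bigl(P\cap[0,i/M)\times[0,k/N)\bigr),\qquad0\le i,k\le M,$$
is an array of order $M$ with deviation at most $D^*(P)$. By (6),
$$s(N)\ge\gamma\log N-\log_2\log N-19.\tag{7}$$
Conversely, given a sequence $\omega$, the set $\{(x_m,m/N):0\le m<N\}$ has star discrepancy at most $1+\max_{n\le N}D_n^*$. Hence $\limsup s(N)/\log N\le c^*$. Together with (4) and (7), this gives
$$\gamma\le\liminf_{N\to\infty}\frac{s(N)}{\log N}\le\limsup_{N\to\infty}\frac{s(N)}{\log N}\le c^*\le\gamma.$$
This proves (a). In view of Section 2.3, it also proves (b).

For (c), the inequality $D_n\le2D_n^*$ gives $c\le2c^*$. Now let $\omega$ be any sequence, and let $h(k)$ be an integer nearest to $(\sup\Delta_k+\inf\Delta_k)/2$. For $N=2^p$, the array
$$U(i,k)=\#\{m<k:x_m<i/N\}-h(k)$$
has deviation at most $\frac12\max_{k\le N}D_k+\frac12$. By (6),
$$\max_{k\le N}D_k\ge(2\gamma-o(1))\log N$$
along the powers of $2$. Consequently $\limsup D_n/\log n\ge2\gamma=2c^*$. $\square$

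## 4. The golden rotation.

Put $\alpha=1/\varphi$, and define
$$\psi(t)=\{t\}-\tfrac12,\qquad S(n)=\sum_{m=1}^n\psi(m\alpha),$$
where $\{t\}$ is the fractional part of $t$. Let $F_1=F_2=1,F_3=2,\ldots$ be the Fibonacci numbers. For $k\ge2$, Binet's formula gives
$$\theta_k:=F_k\alpha-F_{k-1}=(-1)^{k-1}\alpha^k,\qquad F_k=\frac{\varphi^k}{\sqrt5}+O(\alpha^k),\qquad F_k\alpha^k<\frac12.\tag{8}$$
We need one estimate, which is proved in Appendix A.

PROPOSITION 6. *For $n\ge1$,*
$$|S(n)|\le\frac{\log n}{20\log\varphi}+O(1).$$

PROOF OF THEOREM 2. Let $N=2^p$. Choose a Fibonacci number $q$ with $3(N+1)\le q\le6(N+1)$. Consecutive Fibonacci numbers are coprime, so (8) shows that each multiple of $1/q$ lies within $1/q$, modulo $1$, of one of the points $-l\alpha$ with $1\le l\le q$. Hence, for each $0\le i\le N$, there is an integer $l_i\in[1,q]$ such that
$$\xi_i:=\{-l_i\alpha\}\in\Bigl[\frac i{N+1},\frac{i+1}{N+1}\Bigr).$$
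The numbers $\xi_i$ increase with $i$, and $|\xi_i-i/N|\le1/N$.

For $0\le x<1$ we have $\mathbf 1\{\{t\}<x\}-x=\psi(t-x)-\psi(t)$. Summing this identity over $t=\alpha,2\alpha,\ldots,k\alpha$ gives
$$\#\{1\le m\le k:\{m\alpha\}<\xi_i\}=k\xi_i+S(k+l_i)-S(l_i)-S(k).\tag{9}$$
The left side is an array of order $N$. Therefore so is
$$U(i,k)=\#\{1\le m\le k:\{m\alpha\}<\xi_i\}+\lfloor S(l_i)\rfloor+\lfloor S(k)\rfloor.$$
Since $k+l_i\le13N$, identity (9) and Proposition 6 give
$$\operatorname{dev}(U)\le3+\max_{n\le13N}|S(n)|\le\frac{\log N}{20\log\varphi}+O(1).$$
Compare this with (6) and let $p\to\infty$. We obtain $\gamma\le1/(20\log\varphi)$, and Theorem 1 completes the proof. $\square$

## 5. Proof of the closing inequality (5).

### 5.1. *Reduction to one direction.*

We repair two opposite sides of the array at a time. The next lemma repairs the sides $k=0$ and $k=N$. It also allows the other two sides to be altered near the corners.

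LEMMA 7. *Let $N=2^p$, let $a\ge2$ be an integer, and let $U$ be an array of order $N$ with $\operatorname{dev}(U)\le a$. Let $L,R:\{0,\ldots,N\}\to\mathbb Z$ satisfy:*

(i) *$R-L$ is nondecreasing, $L(0)=R(0)=L(N)=0$ and $R(N)=N$;*

(ii) *$|L(k)|\le a$ and $|R(k)-k|\le a$ for all $k$;*

(iii) *$L(k)=U(0,k)$ and $R(k)=U(N,k)$ for $8a\le k\le N-8a$.*

*Then there is an array $V$ of order $N$ such that*
$$V(0,k)=L(k),\quad V(N,k)=R(k),\quad V(i,0)=0,\quad V(i,N)=i$$
*for all $i,k$, and*
$$\operatorname{dev}(V)\le a+\tfrac12\log_2a+5.\tag{10}$$

PROOF OF PROPOSITION 5. If $N<16a$, use (3). Otherwise let $U$ be the given array, and put $T(k)=U(N,k)-U(0,k)$. This function is nondecreasing and satisfies $|T(k)-k|\le2a$.

On $[8a,N-8a]$, set $L=U(0,\cdot)$ and $R-L=T$. At $k=0$ and $k=N$, give $L$ and $R-L$ the values required by (i). On each of the two remaining intervals, define $L$ and $R-L$ to be the integer parts of their linear interpolants.

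Since $T(8a)\ge0$ and $T(N-8a)\le N$, the function $R-L$ is nondecreasing. Also $|L(k)|\le a$ and $|R(k)-k|\le a+2$. Thus Lemma 7 applies with $a+2$ in place of $a$. It produces an array $V$ with $V(i,0)=0$ and $V(i,N)=i$, whose deviation is at most an integer $a_1$ with
$$2\le a_1\le a+\tfrac12\log_2a+9\le6a.$$

Apply Lemma 7 again, to the transpose of $V$, with $a_1$ in place of $a$ and with $L(i)=0$, $R(i)=i$. The resulting array is closed, so it equals $A_\sigma$ for a permutation $\sigma$. Its deviation is at most
$$a_1+\tfrac12\log_2(6a)+5\le a+\log_2a+16.\qquad\square$$

The rest of this section proves Lemma 7.

### 5.2. *The construction.*

For $0\le j\le p$, a *column of level $j$* is an interval $[l,r]\subset[0,N]$ such that $r-l=N2^{-j}$ and $l$ is a multiple of $r-l$. Put
$$k_j=8a\,2^j,\qquad K_j=\{k:k_j\le k\le N-k_j\}.$$
The sets $K_j$ decrease with $j$, and $K_p$ is empty.

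By induction on $j$, we define $V(i,\cdot)$ at the endpoints of the columns of level $j$. The following properties will hold for each such column $[l,r]$:

(A) $V(i,0)=0$ and $V(i,N)=i$ for $i\in\{l,r\}$;

(B) the *count* $q(k)=V(r,k)-V(l,k)$ is nondecreasing in $k$;

(C) $V(i,k)=U(i,k)$ for $i\in\{l,r\}$ and $k\in K_j$.

At level $0$, set $V(0,\cdot)=L$ and $V(N,\cdot)=R$. Then (A)–(C) follow from (i) and (iii).

Now let $[l,r]$ have level $j<p$ and midpoint $m$. We must divide its count between its two halves. Outside $K_j$ the division will be even. Inside $K_j$ it will move toward the division made by $U$, as fast as monotonicity allows. For $k\in K_j$, put
$$t(k)=U(m,k)-U(l,k),\qquad \tau(k)=\tfrac12\min\{q(k)-q(k_j),\ q(N-k_j)-q(k)\}\ge0.$$
Define
$$z(k)=\begin{cases}\operatorname{median}\{q(k)/2-\tau(k),\ t(k),\ q(k)/2+\tau(k)\},&k\in K_j,\\ q(k)/2,&k\notin K_j,\end{cases}$$
and set
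$$V(m,k)=V(l,k)+\lfloor z(k)\rfloor.\tag{11}$$

Property (A) holds at $m$, because $0,N\notin K_j$, $q(0)=0$, and $q(N)=r-l$ is even.

For (B), note that $\tau$ vanishes at both ends of $K_j$, so the two formulas for $z$ agree there. Let $\nu=q(k+1)-q(k)$, a nonnegative integer. We claim that $z(k+1)-z(k)\in[0,\nu]$. This is clear when the formula $q/2$ applies at both points. Otherwise both points lie in $K_j$. The function $\tau$ then changes by at most $\nu/2$, so each of $q/2\pm\tau$ increases by an amount in $[0,\nu]$. The same is true of $t$, because by (C) both $t$ and $q-t=U(r,\cdot)-U(m,\cdot)$ are nondecreasing on $K_j$. Taking the median preserves this property, which proves the claim. Since $\nu$ is an integer, the increment of $\lfloor z\rfloor$ also lies in $[0,\nu]$. Thus the counts of both halves are nondecreasing.

For (C), the bound $\operatorname{dev}(U)\le a$ gives, for $k\in K_j$,
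$$|q(k)-k2^{-j}|\le2a,\qquad |t(k)-q(k)/2|=\Bigl|U(m,k)-\frac{U(l,k)+U(r,k)}2\Bigr|\le2a.$$
A point $k\in K_{j+1}$ is at distance at least $8a\,2^j$ from both ends of $K_j$. Hence $\tau(k)\ge\frac12(8a-4a)=2a$. The median is then $t(k)$, and $V(m,k)=U(m,k)$.

This completes the induction. Property (B) at level $p$ says that $V$ is an array, and its boundary values are those required.

### 5.3. *The deviation.*

Fix $k$, and put $E(i)=V(i,k)-ik/N$. Let $J\le p$ be the least level with $k\notin K_J$. We first show that
$$|E(i)|\le a+1\quad\text{at all endpoints of columns of level }J.\tag{12}$$
If $J=0$, this follows from (ii). If $J\ge1$, consider a column $[l,r]$ of level $J-1$, with midpoint $m$. By (C), $|E(l)|\le a$ and $|E(r)|\le a$. The median $z(k)$ lies between $q(k)/2$ and $t(k)$. By (11), therefore, $V(m,k)$ is the integer part of a number lying between
$$\frac{V(l,k)+V(r,k)}2\quad\text{and}\quad U(m,k).$$
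Both of these are within $a$ of $mk/N$, and (12) follows.

At every level $j\ge J$, the count $q(k)$ is divided into $\lfloor q(k)/2\rfloor$ and $\lceil q(k)/2\rceil$. Hence
$$\Bigl|E(m)-\frac{E(l)+E(r)}2\Bigr|\le\frac12.$$
Put $u=\lceil\log_2(11a)\rceil$. It follows that
$$|E(i)|\le a+1+u/2\quad\text{at all endpoints of columns of level }\min\{J+u,p\}.\tag{13}$$
If $J+u\ge p$, this covers every $i$. Assume from now on that $J+u<p$.

Suppose that $k\le N/2$. Since $k\notin K_J$, we have $k<k_J$. By (12), each column of level $J$ has count
$$q(k)\le k2^{-J}+2(a+1)\le11a.$$
After $u$ even divisions, each column $[l,r]$ of level $J+u$ has count at most $1$. Also $(r-l)k/N=k2^{-J-u}\le1$. For $l\le i\le r$, both $V(i,k)-V(l,k)$ and $(i-l)k/N$ therefore lie in $[0,1]$. Thus
$$|E(i)-E(l)|\le1.\tag{14}$$

If $k>N/2$, use instead the complementary count $q(N)-q(k)$. Here $N-k<k_J$, so by (12) this count is at most $11a$ at level $J$. It too is divided evenly at each later level, because $q(N)=r-l$ is even. In a column of level $J+u$, both
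$$(i-l)-\bigl(V(i,k)-V(l,k)\bigr)\quad\text{and}\quad(i-l)(N-k)/N$$
then lie in $[0,1]$, and (14) holds again.

By (13) and (14),
$$|E(i)|\le a+2+u/2\le a+\tfrac12\log_2a+5$$
for every $i$. This proves (10), and with it Lemma 7. $\square$

## APPENDIX A: PROOF OF PROPOSITION 6

Put $\varepsilon_k=(-1)^{k-1}$, so that $\theta_k=\varepsilon_k\alpha^k$. Let $k\ge2$ and $1\le m<2F_k$, with $m\ne F_k$. By (8), $m\alpha$ differs by less than $1/F_k$ from the noninteger $mF_{k-1}/F_k$. Hence
$$\psi(m\alpha)=\psi(mF_{k-1}/F_k)+m\theta_k/F_k.$$
The values of $\psi$ at the nonzero multiples of $1/F_k$ modulo $1$ sum to zero, and $\psi(F_k\alpha)=\theta_k-\varepsilon_k/2$. We obtain
$$S(F_k)=\frac{(F_k+1)\theta_k}2-\frac{\varepsilon_k}2=-\frac{\varepsilon_k\alpha}{\sqrt5}+O(\alpha^k)\tag{A.1}$$
and
$$S(F_k+n)=S(F_k)+S(n)+n\theta_k,\qquad0\le n<F_k.\tag{A.2}$$

Write $n$ in its Zeckendorf representation
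$$n=F_{k_1}+\cdots+F_{k_r},\qquad k_1\ge2,\quad k_{v+1}\ge k_v+2.$$
Each term exceeds the sum of the preceding ones, so (A.2) can be iterated. Using (A.1) and (8), and summing the geometric errors, we get
$$\sqrt5\,S(n)=-\sum_{v=1}^r\varepsilon_{k_v}(\alpha-z_v)+O(1),\qquad z_v=\sum_{u<v}\alpha^{k_v-k_u}.\tag{A.3}$$
Since $z_v\le\alpha^2+\alpha^4+\cdots=\alpha$, every factor $\alpha-z_v$ is nonnegative.

To bound either sign of (A.3), we may therefore discard the terms in which $k_v$ has the unfavorable parity. We may also delete the indices of that parity from the remaining sums $z_v$, since this only increases the factors $\alpha-z_v$. Put $\beta=\alpha^2$ and $M=k_r/2$. It now suffices to prove that, for all integers $1\le j_1<\cdots<j_w\le M$,
$$\alpha w-\sum_{u<v}\beta^{j_v-j_u}\le\frac M{2\sqrt5}+O(1).\tag{A.4}$$
Indeed, (A.3) and (A.4) give $|S(n)|\le k_r/20+O(1)$, and $k_r\le\log n/\log\varphi+2$.

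To prove (A.4), we group the pairs by the value of $v-u$, as in Hubbard's treatment of one-dimensional lattice gases [8]. For every integer $e$,
$$\beta^e\ge1-\frac{\sqrt5}2e.$$
This is clear for $e\ge0$. For $e<0$ it follows from Bernoulli's inequality, since $\beta^{-1}=1+\varphi$.

Fix $t\ge1$, and apply this inequality with $e=j_{u+t}-j_u-2t$. Because $\sum_u(j_{u+t}-j_u)\le tM$, we obtain
$$\sum_{u=1}^{w-t}\beta^{j_{u+t}-j_u}\ge\beta^{2t}\Bigl[(w-t)(1+\sqrt5\,t)-\frac{\sqrt5}2\,tM\Bigr].$$
This also holds for $t\ge w$, when the left side is zero and the right side is nonpositive. Now sum over $t\ge1$, using
$$\sum_{t\ge1}\beta^{2t}=\frac{\alpha^2}{\sqrt5},\qquad\sum_{t\ge1}t\beta^{2t}=\frac15,\qquad\frac{\alpha^2+1}{\sqrt5}=\alpha.$$
The result is
$$\sum_{u<v}\beta^{j_v-j_u}\ge\alpha w-\frac M{2\sqrt5}-O(1),$$
which is (A.4). $\square$
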